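\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\AAinf}{\mathbb{A}_{\mathrm{inf}}}
\newcommand{\BdR}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\OB}{\mathcal{O}\mathbb{B}_{\mathrm{dR}}}
\newcommand{\DdR}{\mathbf{D}_{\mathrm{dR}}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\rk}{\operatorname{rk}}
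\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Kbar}{\overline{K}}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\renewcommand{\thesection}{\Roman{section}}
\newtheorem{maintheo}{Theorem}
\renewcommand{\themaintheo}{\Alph{maintheo}}
\newtheorem{maincoro}[maintheo]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\title{De Rham local systems and universal norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the universal norms in the middle cohomology of a perfectoid tower of projective varieties over a $p$-adic field, with coefficients in a geometrically semisimple de Rham local system. They come from the largest local subsystem with positive Hodge--Tate weights. This extends the theorem of Perrin-Riou and Berger to every dimension. It implies that, on a compact Shimura variety of Hodge type, middle-degree Abel--Jacobi classes which are norm-compatible at full $p$-power level are torsion locally at $p$.
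\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $K$ be a finite extension of $\Qp$, with algebraic closure $\Kbar$ and Galois group $G_K$, and let $C$ be the completion of $\Kbar$. Put $K_m=K(\mu_{p^m})$, $H_K=\Gal(\Kbar/K_\infty)$ and $\Gamma_K=G_K/H_K$. The cyclotomic character $\chi$ has Hodge--Tate weight $1$. For a de Rham representation $V$, we write $H^1_g(K_m,V)$ for the kernel of $H^1(K_m,V)\to H^1(K_m,\BdR\otimes V)$, and $\Fil^jV$ for the largest subrepresentation with weights $\geq j$. Berger proved in \cite{Be05} that, up to torsion over the Iwasawa algebra, the norm-compatible families of classes in the groups $H^1_g(K_m,V)$ all come from $\Fil^1V$. We study the same question when the variety that gives rise to $V$ grows together with the field.

Let $X$ be a smooth, projective, geometrically connected variety of dimension $d\geq1$ over $K$. A \emph{tower} is a sequence $\cdots\to X_1\to X_0=X$ of finite surjective maps between smooth projective $K$-schemes of pure dimension $d$. The maps need not be \'etale or Galois. The tower is \emph{perfectoid} if there is a perfectoid space $X_\infty\sim\varprojlim X_{n,C}$. Examples are given by modular curves and by compact Shimura varieties of abelian type, with full level $p^n$ \cite{Sc15,Sh17}, by multiplication by $p$ on an abelian variety \cite{B+22}, and by products of such towers.

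Let $\LL$ be a de Rham $\Zp$-local system on $X$, and let $\Fil^j\LL$ be its largest local subsystem with weights $\geq j$. We say that $\LL$ is \emph{geometrically semisimple} if $\LL[1/p]$ is semisimple on $X_{\Kbar}$. This holds for every representation of $G_K$, and, by Deligne's theorem, for the cohomology of every smooth projective family over $X$. Set
\begin{gather*}
T_n(\LL)=H^d(X_{n,\Kbar},\LL(d)),\qquad V_n(\LL)=T_n(\LL)[1/p],\\
\tH(\LL)=\varprojlim_n T_n(\LL),\qquad H^1_{\Iw}(\LL)=\varprojlim_{m,n}H^1(K_m,T_n(\LL)),
\end{gather*}
the limits being taken along push-forward and corestriction. Thus $\tH(\LL)$ is the completed homology of the tower in degree $d$. An element of $H^1_{\Iw}(\LL)$ is a \emph{universal norm} if its image in $H^1(K_m,V_n(\LL))$ lies in $H^1_g$ for all $m$ and $n$. These elements form a submodule $H^1_{\Iw}(\LL)_g$, which our main theorem describes.

\begin{maintheo}\label{thA}
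Suppose that the tower is perfectoid and that $\LL$ is de Rham and geometrically semisimple.
\begin{enumerate}
\item An element of $H^1_{\Iw}(\LL)$ is a universal norm if and only if, for all $m$ and $n$, its image in $H^1(K_m,V_n(\LL))$ comes from $H^1(K_m,V_n(\Fil^1\LL))$.
\item There is an exact sequence
\[0\to H^1_{\Iw}(\Fil^1\LL)\to H^1_{\Iw}(\LL)_g\to\tH(\LL/\Fil^1\LL)^{H_K}.\]
\item If the weights of $\LL$ are $\geq0$, then $H^1_{\Iw}(\LL)_g=H^1_{\Iw}(\Fil^1\LL)$.
\end{enumerate}
\end{maintheo}

If every $X_n$ is replaced by a point, this is Berger's theorem, and the last term in (2) is its torsion term. For $d\geq1$, Berger's theorem at each level only leads to $\Fil^1V_n(\LL)$. That space is usually much bigger than $V_n(\Fil^1\LL)$: on modular curves with $\LL=\Zp$, for instance, every ordinary cusp form of weight $2$ contributes to it. The main point is that none of these extra classes survives in the limit.

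\begin{maintheo}\label{thB}
Under the same hypotheses, let $j\in\ZZ$ and $y\in\tH(\LL)$. The image of $y$ in $V_n(\LL)$ lies in $\Fil^jV_n(\LL)$ for all $n$ if and only if $y\in\tH(\Fil^j\LL)$.
\end{maintheo}

Here is a consequence for Euler systems. Its hypothesis holds for products of modular curves and for compact Shimura varieties of Hodge type.

\begin{maincoro}\label{corC}
Suppose that the tower is perfectoid and that the $K$-algebra $\varinjlim\cO(X_n)$ contains $K_\infty$. Let $r\leq d$, and let $c_n\in H^1(K,H^d(X_{n,\Kbar},\Zp(r)))$ be classes which are compatible with push-forward and lie in $H^1_g$ after inverting $p$. Then every $c_n$ is torsion.
\end{maincoro}

Motivic classes lie in $H^1_g$ by \cite{NN16}. Kato's classes have $d=1$ and $r=2$, just outside this range, and they do live in completed homology \cite{Na23,CW21}. Heegner points ($d=r=1$), Beilinson--Flach classes ($d=r=2$) and diagonal cycles ($d=3$, $r=2$) are inside it. Their known norm relations hold in smaller towers, after an ordinary projection \cite{Lo21}. By the corollary, no family of motivic classes in these degrees is norm-compatible at full level unless it is locally torsion at $p$. This agrees with the expectations of Loeffler and Zerbes \cite{LZ20}.

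The proof of Theorem \ref{thB} goes as follows. By Scholze's comparison theorem, $y$ defines a linear form on the top cohomology of the vector bundle $\LL^*\otimes\cO$ on $X_\infty$. We consider the largest part of this bundle that the form kills. Serre duality and the Higgs field show that this annihilator is algebraic and can be read off on any small disc. Frobenius shows that on a suitable disc it is defined over $\Qp$. Hence it comes from a local system on $X$. The comparison theorem and the vanishing above degree $d$ are used as in \cite[\S IV.2]{Sc15}. The idea of turning a Hodge--Tate condition into a subrepresentation by means of Frobenius is that of \cite[\S II.1]{Be05}.

The study of universal norms began with Mazur's work on abelian varieties \cite{Ma72}. Coates and Greenberg \cite{CG96} treated abelian varieties over all deeply ramified fields, and asked about general representations. For the cyclotomic extension, Perrin-Riou settled the crystalline and semistable cases over an unramified base \cite{PR00,PR01}, and Berger the de Rham case. Ponsinet \cite{Po20,Po24} has results over other perfectoid fields, and Schneider and Steingart \cite{SS26} study Lubin--Tate extensions. In all these works the representation is fixed. We use Berger's theorem as an input and keep the constant field extension cyclotomic, so we do not address the question of Coates and Greenberg for other fields.

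\section{Higgs fields and completed homology}\label{I}

This chapter is geometric. We attach linear forms to the elements of $\tH(\LL)$, localize them on small discs, and prove that their annihilator is a local system (Proposition \ref{ann}). Galois cohomology appears only in the next chapter.

\subsection{Perfectoid towers}\label{I1}
Fix a perfectoid tower. The relation $X_\infty\sim\varprojlim X_{n,C}$ means that $|X_\infty|=\varprojlim|X_{n,C}|$, and that $X_\infty$ is covered by affinoid perfectoid opens on which the functions of finite level are dense \cite[Definition 2.4.1]{SW13}. Cohomology is pro-\'etale, except when we write $|X_\infty|$.

Let $\Ainf=W(\cO_C^\flat)$, with its Frobenius $\phi$ and its map $\theta$ to $\cO_C$, and let $\AAinf$ be the corresponding sheaf. Choose $\varpi\in\cO_C^\flat$ with $\theta([\varpi])=p$. The word ``almost'' refers to the ideal $\mathfrak m$ of $\Ainf$ generated by the $[\varpi^{1/p^s}]$. We use the following known facts.

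\begin{prop}\label{known}
\begin{enumerate}
\item $H^i(|X_\infty|,\cF)=0$ for $i>d$ and every abelian sheaf $\cF$.
\item Let $\EE$ be a $\Zp$-local system on an affinoid perfectoid space over $C$. The higher cohomology of $\EE\otimes\hO^+/p^k$, $\EE\otimes\hO^+$ and $\EE\otimes\AAinf$ is almost zero. So is that of a finite locally free $\hO^+$-module which is free modulo $p$.
\item If $\EE$ is a $\Zp$-local system on $X$, then $H^i(X_\infty,\EE/p^k)=\varinjlim_nH^i(X_{n,C},\EE/p^k)$, and
\[H^i(X_\infty,\EE/p^k)\otimes\cO_C\to H^i(X_\infty,\EE/p^k\otimes\hO^+)\]
is an almost isomorphism. The same holds with $\Ainf/[\varpi^k]$ and $\AAinf/[\varpi^k]$ in place of $\cO_C$ and $\hO^+$.
\end{enumerate}
\end{prop}

\begin{proof}
The space $|X_\infty|$ is spectral of dimension $\leq d$, so (1) follows from \cite{Sr92}. For $\cO^+/p$, (2) is almost purity, see \cite[Proposition 7.13]{Sc12} and \cite[Lemma 4.12]{Sc13}. For $\cO^+/p$, (3) follows from \cite[Theorem 5.1]{Sc13} and \cite[Corollary 7.18]{Sc12}, as in \cite[Theorem IV.2.1]{Sc15}. The other cases follow by d\'evissage and inverse limits, as in \cite[Theorem 6.5]{Sc13}.
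\end{proof}

Write $\cH(\cF)=H^d(|X_\infty|,\cF)$. By (1), this functor is right exact. From now on $\EE=\LL^*$. Let $\cE^+$ be the restriction of $\EE\otimes\hO^+$ to $|X_\infty|$, and let $\cE=\cE^+[1/p]$. Vector bundles on perfectoid spaces satisfy pro-\'etale descent \cite[Lemma 17.1.8]{SW20}, so $\cE$ is a vector bundle.

By (2) and (3), $H^i(X_\infty,\EE/p^k)\otimes\cO_C$ is almost isomorphic to $H^i(|X_\infty|,\cE^+/p^k)$. In particular $H^{d+1}(X_\infty,\EE/p^k)=0$. By Poincar\'e duality, $\tH(\LL)$ is the Pontryagin dual of $\varinjlim_kH^d(X_\infty,\EE/p^k)$. So every saturated local subsystem $\LL'\subset\LL$ gives an exact sequence of compact modules
\begin{equation}\label{leftex}
0\to\tH(\LL')\to\tH(\LL)\to\tH(\LL/\LL').
\end{equation}

\begin{lemm}\label{forms}
Every $y\in\tH(\LL)$ defines linear forms
\[\tilde\omega_y:H^d(X_\infty,\EE\otimes\AAinf)\to\Ainf,\qquad\omega_y:H^d(X_\infty,\EE\otimes\hO^+)\to\cO_C,\]
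such that $\tilde\omega_y\phi=\phi\tilde\omega_y$ and $\theta\tilde\omega_y=\omega_y\theta$. They are functorial in $\LL$ and compatible with $G_K$. After inverting $p$, the form induced by $\omega_y$ on $H^d(X_{n,C},\EE\otimes\hO)=V_n(\LL)^*\otimes C$ is evaluation at $y$. If the form induced on $\cH(\cE)$ is zero, then $y=0$.
\end{lemm}

\begin{proof}
The element $y$ is a compatible family of maps $H^d(X_\infty,\EE/p^k)\to\ZZ/p^k$. By Proposition \ref{known}(3), these give compatible maps
\[\mathfrak m\otimes H^d(X_\infty,\EE\otimes\AAinf)\to\Ainf/(p^k,[\varpi^k]).\]
Teichm\"uller expansions show that $\operatorname{Hom}(\mathfrak m,\Ainf)=\Ainf$, so their limit defines $\tilde\omega_y$. The construction of $\omega_y$ is the same, and the compatibilities follow from it.

The map $\cH(\cE^+)\to\cH(\cE^+/p^k)$ is surjective, and its target is almost $H^d(X_\infty,\EE/p^k)\otimes\cO_C$. This proves the last assertion.
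\end{proof}

\subsection{Residues}\label{I2}
A \emph{lattice} in a vector bundle $\cF$ on $X_\infty$ is an $\cO^+$-submodule $\cF^+$ which, in local trivializations, lies between $p^a(\cO^+)^r$ and $p^{-a}(\cO^+)^r$ for some $a$. One obtains a lattice by adding up the extensions by zero of the $(\cO^+)^r$ from a finite trivializing cover by affinoids. Any two lattices are commensurable, and $\cE^+$ is a lattice in $\cE$.

A $C$-linear form on $\cH(\cF)$ is \emph{bounded} if it is bounded on the image of $\cH(\cF^+)$. For example $\omega_y$ is bounded. Bounded forms pull back along maps of bundles. If $0\to\cF'\to\cF\to\cF''\to0$ is exact, a bounded form which kills $\cH(\cF')$ induces a bounded form on $\cH(\cF'')$. Indeed, the image of a lattice is a lattice, and $\cH$ is right exact.

Fix a finite morphism $f:X\to\mathbf P^d_K$. Let $x\in X(K')$, with $K'/K$ finite, be a point above $\mathbf A^d$ at which $f$ is \'etale. Let $u_1,\dots,u_d$ be the affine coordinates centred at $f(x)$. For large $a$, the component $U$ of $\{|u_i|\leq|p^a|\}\subset X_{K'}$ containing $x$ is a polydisc. Put
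\[\Sigma=\{|u_1|=\dots=|u_d|=|p^a|\}\subset U_C,\]
and let $\Sigma_n$ and $\Sigma_\infty$ be its preimages in the tower.

For large $a$, the space $\Sigma_\infty$ is affinoid perfectoid and $\bigcup_n\cO(\Sigma_n)$ is dense in $\cO(\Sigma_\infty)$. To see this, cover the fibre over $x$ by finitely many affinoid perfectoid opens as in \S\ref{I1}, lying over a fixed polydisc. They are preimages of opens of a single $X_{n,C}$. For large $a$, the preimage of $U_C$ in $X_{n,C}$ is a disjoint union of pieces, each contained in one of these opens. So $\Sigma_\infty$ is a finite disjoint union of open and closed parts of rational subsets of the chosen affinoids. For such $a$ we call $U$ a \emph{small disc}, and $\Sigma$ its \emph{boundary}.

The coordinates $(p^a:u_1:\dots:u_d)$ define a cover of $\mathbf P^d_C$ by $d+1$ polydiscs, and $\Sigma$ is open and closed in the preimage of their intersection. \v{C}ech cohomology therefore gives a map
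\[\partial_\Sigma:\cF(\Sigma_\infty)\to\cH(\cF),\]
functorial in the sheaf $\cF$. There are compatible maps at finite level and in pro-\'etale cohomology, which we denote in the same way. If $\omega$ is bounded, then $\omega\partial_\Sigma$ is continuous.

\begin{lemm}\label{serre}
Let $P$ be a vector bundle on $X_C$, and let $\omega$ be a bounded form on $\cH(P\otimes\cO_{X_\infty})$.
\begin{enumerate}
\item If $\omega$ kills $H^d(X_{n,C},P)$ for all $n$, then $\omega=0$.
\item There is a saturated coherent subsheaf $Q(\omega)\subset P$ such that, for every small disc,
\[Q(\omega)(\Sigma)=\{s\in P(\Sigma):\omega\partial_\Sigma(gs)=0\text{ for all }g\in\cO(\Sigma_\infty)\}.\]
If $Q(\omega)=P$, then $\omega=0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\cF=P\otimes\cO_{X_\infty}$. Let $\cF_0$ be the direct limit of the inverse images on $|X_\infty|$ of the sheaves $P\otimes\cO_{X_{n,C}}$, so that $\cH(\cF_0)=\varinjlim H^d(X_{n,C},P)$. The map $\cF_0\oplus p^k\cF^+\to\cF$ is surjective for every $k$, and remains so after applying $\cH$. This gives (1).

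Let $\cO_n$ be the direct image of $\cO_{X_{n,C}}$ on $X_C$, which is a vector bundle. By Serre duality, the restriction of $\omega$ to $H^d(X_C,P\otimes\cO_n)$ comes from a map $\eta_n:P\otimes\cO_n\to\Omega^d$. The trace map of $X$ factors through that of $\mathbf P^d$. Hence, for $s\in P(\Sigma)$ and $g\in\cO(\Sigma_n)$,
\[\omega\partial_\Sigma(gs)=\pm\operatorname{res}\eta_n(s\otimes g),\]
where $\operatorname{res}$ is the coefficient of $du_1\wedge\dots\wedge du_d/u_1\cdots u_d$. Multiplying $g$ by Laurent monomials, we see that this vanishes for all $g$ if and only if $\eta_n(s\otimes g)=0$ for all $g$.

Let $Q(\omega)$ be the intersection of the kernels of the maps $P\to\cO_n^*\otimes\Omega^d$ given by the $\eta_n$. These kernels are saturated, so finitely many of them already cut out $Q(\omega)$. The formula in (2) follows by density. If $Q(\omega)=P$, all $\eta_n$ vanish and (1) applies.
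\end{proof}

\subsection{De Rham local systems}\label{I3}
A \emph{Higgs bundle} on $X$, or on a small disc, will mean a finitely graded vector bundle $P=\bigoplus P^i$ with linear maps $\vartheta:P^i\to P^{i-1}\otimes\Omega^1$ such that $\vartheta\wedge\vartheta=0$. Morphisms and subobjects respect the grading. The sums $P^{\leq i}$ are Higgs subbundles.

We recall the graded case of the $p$-adic Simpson correspondence of Hyodo and Faltings, in the language of \cite{Sc13,LZ17}. Put
\[\cS(P)=\Big(\bigoplus_iP^i\otimes\gr^{-i}\OB\Big)^{\vartheta=0},\]
where $\vartheta$ acts on the second factor as the graded of the connection. Pro-\'etale locally, $\gr^0\OB$ is a polynomial ring over $\hO$ in $d$ variables, on which $\vartheta$ acts by differentiation \cite[Corollary 6.15]{Sc13}. As $\vartheta$ is nilpotent on $P$, setting the variables to zero identifies $\cS(P)$, locally and functorially, with $\bigoplus P^i\otimes\hO(-i)$. So $\cS$ is an exact functor to locally free $\hO$-modules. If $P=P^i$, then $\cS(P)=P^i\otimes\hO(-i)$ globally. We also write $\cS(P)$ for the resulting vector bundle on $X_\infty$. The functor $P\mapsto\cS(P)(\Sigma_\infty)$ is exact, because $\Sigma_\infty$ is affinoid.

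From now on $\LL$ is de Rham, and $E$ is the Higgs bundle $\gr\,\DdR(\EE)$. The filtered isomorphism $\EE\otimes\OB=\DdR(\EE)\otimes\OB$ gives
\[\EE\otimes\hO=\cS(E).\]
The weights of $\LL$ are the integers $i$ with $E^i\neq0$. By \cite[Theorem 3.9]{LZ17}, a local system on a connected smooth rigid space is de Rham as soon as its fibre at one classical point is, and $\DdR$ then commutes with taking fibres. In particular a local subsystem of $\EE$, over $X$ or over a small disc, is de Rham and defines a Higgs subbundle of $E$.

\begin{lemm}\label{propag}
Let $P$ be a Higgs bundle on $X$, and let $\omega$ be a bounded form on $\cH(\cS(P))$. If $\omega\partial_\Sigma=0$ for one small disc, then $\omega=0$.
\end{lemm}

\begin{proof}
Let $P^i$ be the lowest nonzero piece, and let $\omega'$ be the pullback of $\omega$ to $\cH(\cS(P^i))$. The saturated subsheaf $Q(\omega')$ equals $P^i$ over $\Sigma$, hence on all of $X_C$. So $\omega'=0$ by Lemma \ref{serre}. Then $\omega$ comes from a bounded form on $\cH(\cS(P/P^i))$, which satisfies the same hypothesis. We conclude by induction.
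\end{proof}

\subsection{Annihilators}\label{I4}
Fix a $G_K$-stable submodule $M\subset\tH(\LL)$. Our aim is the following result.

\begin{prop}\label{ann}
Let $P\subset E$ be a nonzero Higgs subbundle such that $\omega_y$ kills $\cH(\cS(P))$ for all $y\in M$. Then there is a saturated local subsystem $\LL'\neq\LL$ such that $M\subset\tH(\LL')$.
\end{prop}

Let $E_\eta$ be the generic fibre of $E$, a graded vector space over $K(X)$. Every graded $\vartheta$-stable subspace $B\subset E_\eta$ has a \emph{model}: a Higgs bundle $P$ with an injective morphism $P\to E$ whose generic image is $B$. Indeed, once $P^{i-1}$ is chosen, the coherent sheaf $\{e\in E^i\cap B^i:\vartheta e\in P^{i-1}\otimes\Omega^1\}$ has generic fibre $B^i$. We take for $P^i$ a subsheaf of full rank which is a sum of line bundles. Over a dense open set, $P$ is a subbundle of $E$, and there we denote it by $B$ as well.

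\begin{defi}
The subspace $B$ is \emph{negligible} if $\omega_y$ kills $\cH(\cS(P))$ for all $y\in M$.
\end{defi}

By Lemma \ref{propag}, this holds if and only if the forms $\omega_y\partial_\Sigma$ kill $\cS(B)(\Sigma_\infty)$ for one, or equivalently for every, small disc in that dense open set. So the notion does not depend on the model, and it passes to subobjects and to sums. Let $Z\subset E_\eta$ be the largest negligible subspace. The next lemma says that it is still the largest one on a small disc.

\begin{lemm}\label{maximal}
There is a dense Zariski open $X^\circ\subset X$, over which a model of $Z$ is a subbundle of $E$, with the following property. Let $U$ be a small disc in $X^\circ$, and let $F\subset E|_U$ be a Higgs subbundle such that $\omega_y\partial_\Sigma$ kills $\cS(F)(\Sigma_\infty)$ for all $y\in M$. Then $F\subset Z|_U$.
\end{lemm}

\begin{proof}
Fix a weight $i$. Put $B^i=\{e\in E^i_\eta:\vartheta e\in Z^{i-1}\otimes\Omega^1\}$, and let $P$ be a model of $Z^{<i}\oplus B^i$. As $Z^{<i}$ is negligible, each $\omega_y$ with $y\in M$ induces a bounded form $\omega_{y,i}$ on $\cH(\cS(P^i))$. Let $Q\subset P^i_C$ be the intersection of the sheaves $Q(\omega_{y,i})$.

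The generic fibre of $Q$ is stable under $G_K$, since $M$ is. Its reduced echelon basis therefore has entries in $C(X)^{G_K}=K(X)$, so it descends to a subspace $Q_\eta\subset B^i$. By Lemma \ref{serre}(2), $Z^{<i}\oplus Q_\eta$ is negligible. Hence $Q_\eta\subset Z^i$.

Choose $X^\circ$ so that a model of $Z$ and the finitely many models $P$ above are subbundles over it. We show that $F^i\subset Z^i$ by induction on $i$. If $F^{<i}\subset Z^{<i}$, then $F^i\subset B^i$, so that $F^{\leq i}\subset P|_U$. Every section of $\cS(F^i)$ over $\Sigma_\infty$ lifts to $\cS(F^{\leq i})$, and is thus killed by all the $\omega_{y,i}\partial_\Sigma$. By Lemma \ref{serre}(2) we get $F^i(\Sigma)\subset Q(\Sigma)\subset Z^i(\Sigma)$. The map $F^i\to E^i/Z^i$ vanishes on $\Sigma$, and therefore on $U$.
\end{proof}

We now use Frobenius.

\begin{lemm}\label{frob}
Let $U$ be a small disc with centre $x$, let $\EE'\subset\EE|_U$ be a saturated local subsystem, and let $\cZ\subset\EE'\otimes\hO$ be a local direct summand. Suppose that no nonzero $\Zp$-linear form on $\EE'_x$ kills the fibre $\cZ_x\subset\EE'_x\otimes C$. After shrinking $U$ around $x$, the following holds for all $y\in\tH(\LL)$: if $\omega_y\partial_\Sigma$ kills $\cZ(\Sigma_\infty)$, then it kills $(\EE'\otimes\hO)(\Sigma_\infty)$.
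\end{lemm}

\begin{proof}
Put $\cZ^+=\cZ\cap(\EE'\otimes\hO^+)$ and $\cZ_x^+=\cZ_x\cap(\EE'_x\otimes\cO_C)$. Let $\Lambda'$ be the dual of $\EE'_x$. By compactness there is $k\geq2$ such that
\begin{equation}\label{primitive}
\langle v,\cZ_x^+\rangle\not\subset p^{k-1}\cO_C\quad\text{for all }v\in\Lambda'\setminus p\Lambda'.
\end{equation}

Shrink $U$ so that $\EE'/p^k$ is constant on $U_C$. Lift this trivialization to a trivialization of $\EE'$ on a perfectoid profinite \'etale cover of $U_C$, and choose a complement of $\cZ_x^+$ in $\EE'_x\otimes\cO_C$. At every point above $x$, the fibre of $\cZ$ is the graph of a map from $\cZ_x$ to this complement whose matrix is divisible by $p^k$. This is an open condition on the cover. By compactness it holds everywhere once $U$ is shrunk again. Then $\cZ^+$ is locally free, and
\[\cZ^+/p^k=\cZ_x^+\otimes\hO^+/p^k\quad\text{inside }\EE'_x\otimes\hO^+/p^k.\]

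Write $\Sigma_\infty=\operatorname{Spa}(R,R^+)$, and put
\[\widetilde N=(\EE'\otimes\AAinf)(\Sigma_\infty),\qquad N=(\EE'\otimes\hO^+)(\Sigma_\infty).\]
By Proposition \ref{known}(2), the maps
\[\theta:\widetilde N\to N,\qquad\widetilde N/p^k\to\EE'_x\otimes W_k(R^{\flat+}),\qquad\cZ^+(\Sigma_\infty)\to\cZ_x^+\otimes R^+/p^k\]
are almost surjective, and the second is an almost isomorphism. Here the last two are maps of almost modules.

It suffices to show that $\tilde\omega_y\partial_\Sigma$ vanishes on $\widetilde N$. Suppose not, and write it as $p^b\tilde\omega$ with $\tilde\omega:\widetilde N\to\Ainf$ nonzero modulo $p$. The form $\tilde\omega$ commutes with $\phi$. The form $\omega=p^{-b}\omega_y\partial_\Sigma$ takes values in $\cO_C$ on $N$, because $\theta$ is almost surjective.

Reduce $\tilde\omega$ modulo $p^k$ and invert $[\varpi]$. We obtain a $W_k(C^\flat)$-linear map
\[\rho:W_k(R^\flat)\to\Lambda'\otimes W_k(C^\flat)\]
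which commutes with $\phi$ and is nonzero modulo $p$. Its image has finite length and $\phi$ is bijective on it. As $C^\flat$ is algebraically closed, the image is generated by its $\phi$-invariants. So there are $v\in\Lambda'\setminus p\Lambda'$ and $h\in W_k(R^\flat)$ with $\rho(h)=v$ modulo $p^k$.

For large $s$, the element $h'=[\varpi]\phi^{-s}(h)$ lies in $\mathfrak mW_k(R^{\flat+})$, and $\rho(h')=[\varpi]v$. Hence, for $e\in\EE'_x$, the element $e\otimes h'$ lifts to $\widetilde N$, and $\tilde\omega$ sends the lift to $[\varpi]\langle v,e\rangle$ modulo $p^k$. Apply $\theta$ and extend $\cO_C$-linearly. For every $c\in\EE'_x\otimes\cO_C$, we find that $c\otimes\theta(h')$ has a lift $\tilde c\in N$ with
\[\omega(\tilde c)\equiv p\langle v,c\rangle\pmod{p^k}.\]
Since $\omega$ is integral on $N$, this congruence holds for every lift. If $c\in\cZ_x^+$, we can take $\tilde c$ in $\cZ^+(\Sigma_\infty)$, and then $\omega(\tilde c)=0$. This contradicts \eqref{primitive}.
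\end{proof}

\begin{proof}[Proof of Proposition \ref{ann}]
By hypothesis $Z\neq0$. Let $X^\circ$ be as in Lemma \ref{maximal}, and put $\cZ=\cS(Z)\subset\EE\otimes\hO$ over $X^\circ$. Let $\Lambda$ be a fibre of $\LL$, and let $G$ be the image of $\pi_1(X)$ in $\mathrm{GL}(\Lambda)$. Let $Y$ be the corresponding $G$-cover of $X^\circ$, viewed as an inverse limit of Berkovich spaces. For $z\in Y$, put
\[\Lambda_z=\{v\in\Lambda:v\text{ kills the fibre of }\cZ\text{ at }z\}.\]
This submodule is saturated, $\Lambda_{gz}=g\Lambda_z$ for $g\in G$, and
\begin{equation}\label{rank}
\rk\Lambda_z\leq\rk\LL-\rk Z.
\end{equation}

The set of pairs $(z,v)$ with $v\in\Lambda_z$ is closed. Indeed, over a compact part of $X^\circ$ we may pass to a compact cover on which $\cZ$ has a basis $(s_i)$, and there the condition is the vanishing of the continuous functions $|\langle v,s_i(z)\rangle|$. The Grassmannians of $\Lambda$ are compact. It follows that $\rk\Lambda_z$ takes its minimum on a nonempty $G$-stable open set, and that $z\mapsto\Lambda_z$ is continuous there. As the Grassmannians are totally disconnected, this map is constant on connected subsets.

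Choose a small disc $U$ in $X^\circ$ over which the rank is minimal. Then $\Lambda_z$ is constant on each connected component of the pullback of $Y$ to $U$. It thus defines a local subsystem of $\LL|_U$, whose orthogonal we call $\EE'\subset\EE|_U$. We have $\cZ\subset\EE'\otimes\hO$, and the hypothesis of Lemma \ref{frob} holds by the definition of $\Lambda_z$. As $Z$ is negligible, that lemma shows that, after shrinking $U$, the forms $\omega_y\partial_\Sigma$ with $y\in M$ kill $(\EE'\otimes\hO)(\Sigma_\infty)$. Lemma \ref{maximal}, applied to $F=\gr\,\DdR(\EE')$, gives $\rk\EE'\leq\rk Z$. So \eqref{rank} is an equality where the rank is minimal, and therefore everywhere.

We now check that $\Lambda_z$ is stable under $G$. Let $g\in G$, and let $G'$ be an open normal subgroup. The space $Y/G'$ is the analytification of a connected variety, so a path joins the images of $z$ and $gz$ in it. The connected component of $z$ in the preimage of this path maps onto the path. It thus contains $g'gz$ for some $g'\in G'$, and $g'g\Lambda_z=\Lambda_z$. Letting $G'$ shrink, we get $g\Lambda_z=\Lambda_z$.

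Take $z$ above $U$. Then $\Lambda_z$ defines a saturated local subsystem $\LL'\neq\LL$ on $X$, and $(\LL/\LL')^*$ restricts to $\EE'$ on $U$. Let $y\in M$, with image $\bar y$ in $\tH(\LL/\LL')$. We have shown that $\omega_{\bar y}\partial_\Sigma=0$. Lemmas \ref{propag} and \ref{forms} give $\bar y=0$, and $y\in\tH(\LL')$ by \eqref{leftex}.
\end{proof}

\section{Hodge--Tate weights and universal norms}\label{II}

We first deduce Theorem \ref{thB} from Proposition \ref{ann}. We then recall the description of Iwasawa cohomology by $(\phi,\Gamma)$-modules, which lets us apply Theorem \ref{thB} to the coordinates of a universal norm. In this chapter $\LL$ is geometrically semisimple. The functor $V_n$ is then exact on the subquotients of $\LL$.

\subsection{Weights in completed homology}\label{II1}
By \cite[Theorem 8.4]{Sc13}, $V_n(\LL)$ is de Rham, and $V_n(\LL)^*\otimes C$ is built from subquotients of the spaces $H^{d-b}(X_n,E^i\otimes\Omega^b_{X_n})\otimes C(-i-b)$ with $b\geq0$. So if the weights of $\LL$ are $\geq j$, then so are those of $V_n(\LL)$.

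\begin{proof}[Proof of Theorem \ref{thB}]
Let $M$ be the set of $y\in\tH(\LL)$ whose images lie in $\Fil^jV_n(\LL)$ for all $n$. It is stable under $G_K$, and we have just seen that it contains $\tH(\Fil^j\LL)$. We prove the opposite inclusion by induction on the rank of $\LL$. Let $i$ be the lowest weight of $\LL$. If $i\geq j$ there is nothing to prove, so suppose $i<j$.

The piece $E^i$ is a Higgs subbundle of $E$, and it gives $G_K$-equivariant maps
\[H^d(X_n,E^i)\otimes_KC(-i)\to V_n(\LL)^*\otimes C\to(\Fil^jV_n(\LL))^*\otimes C.\]
The composite is zero by Tate's theorem, since $i$ is not a weight of $\Fil^jV_n(\LL)$. So for $y\in M$, the pullback of $\omega_y$ to $\cH(\cS(E^i))$ kills all classes of finite level. It vanishes by Lemma \ref{serre}(1).

Proposition \ref{ann} now gives a saturated $\LL'\neq\LL$ with $M\subset\tH(\LL')$. The map $V_n(\LL')\to V_n(\LL)$ is injective, so $V_n(\LL')\cap\Fil^jV_n(\LL)=\Fil^jV_n(\LL')$. By induction, $M\subset\tH(\Fil^j\LL')\subset\tH(\Fil^j\LL)$.
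\end{proof}

\begin{rema}
For large $j$, the theorem says that $\tH(\LL)\to\prod_nV_n(\LL)$ is injective. Even this can fail without semisimplicity. Let $X$ be an elliptic curve with good ordinary reduction and an endomorphism $\pi$ lifting Frobenius. Its Tate module splits as $T^+\oplus T^-$, with weights $1$ and $0$. The tower obtained by iterating $\pi$ is perfectoid, and $\tH(\Zp)=T^-$. The projection to $T^+$ defines a de Rham local system $0\to T^+\to\LL\to\Zp\to0$. The submodule $\tH(T^+)=T^-\otimes T^+$ of $\tH(\LL)$ dies in every $V_n(\LL)$, because its image in $V_n(T^+)$ lies on the line spanned by the boundary of the fundamental class.
\end{rema}

\subsection{Iwasawa cohomology}\label{II2}
Let $\bA$ be Fontaine's ring in the theory of $(\phi,\Gamma)$-modules \cite{CC99}. It is $p$-adically complete and $p$-torsion free, and it carries commuting actions of $\phi$ and $G_K$. For a finitely generated $\Zp$-representation $T$, possibly with torsion, put $\bD(T)=(\bA\otimes T)^{H_K}$ and $H^1_{\Iw}(K,T)=\varprojlim_mH^1(K_m,T)$. We invert $p$ to define these for $V=T[1/p]$. Let $\psi$ be the usual left inverse of $\phi$.

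\begin{prop}\label{berger}
\begin{enumerate}
\item There is a functorial isomorphism $H^1_{\Iw}(K,T)=\bD(T)^{\psi=1}$, and $\bD(T)^{\phi=1}=T^{H_K}$.
\item The torsion submodule of $H^1_{\Iw}(K,V)$ over $\Zp[[\Gamma_K]][1/p]$ is $V^{H_K}$. For $m\geq2$, the image of $y\in V^{H_K}$ in $H^1(K_m,V)$ is a nonzero multiple of the inflation of its class in $(V^{H_K})_{\Gamma_{K_m}}\simeq H^1(\Gamma_{K_m},V^{H_K})$.
\item Let $V$ be de Rham. Then $H^1_g(K_m,\Fil^1V)=H^1(K_m,\Fil^1V)$. If $y\in H^1_{\Iw}(K,V)$ is a universal norm, its image in $H^1_{\Iw}(K,V/\Fil^1V)$ is torsion.
\end{enumerate}
\end{prop}

Part (1) is due to Fontaine \cite[\S II.1]{CC99}. The first half of (2) is due to Perrin-Riou, see \cite[\S II.2]{Be05}, and the second half is read off from the cocycle in \cite[\S I.5]{CC99}. Part (3) is Berger's theorem \cite[\S II.3]{Be05}.

\begin{lemm}\label{torsion}
Let $V$ be de Rham, and let $y\in V^{H_K}$ be a universal norm. Then the component of $y$ of weight $0$ is zero, and so is the image of $y$ in every $H^1(K_m,V)$.
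\end{lemm}

\begin{proof}
As $V^{H_K}$ is Hodge--Tate, $\Gamma_{K_m}$ acts on it through a sum of powers of $\chi$ when $m$ is large. The image of $y$ in $H^1(K_m,V)$ is then a nonzero multiple of $y^{(0)}\log\chi$, where $y^{(0)}$ is the component of weight $0$. By Tate's computation of the cohomology of the $C(i)$, cup product with $\log\chi$ is an isomorphism from $H^0(K_m,\BdR\otimes V)$ to $H^1(K_m,\BdR\otimes V)$. So $y^{(0)}=0$. The remaining $m$ follow by corestriction.
\end{proof}

\subsection{Universal norms}\label{II3}

\begin{proof}[Proof of Theorem \ref{thA}]
Put $\MM=\LL/\Fil^1\LL$. Then $\Fil^1\MM=0$, since its preimage in $\LL$ has weights $\geq1$.

As a $\Zp$-module, $\bA$ is the completion of a free module. Fix a basis, indexed by a set $I$. Taking coordinates identifies $\varprojlim_n\bA\otimes T_n(\LL)$ with the module of families in $\tH(\LL)^I$ which tend to $0$ in the profinite topology. The first map in \eqref{leftex} is a closed embedding, so that sequence stays exact on such families. We take $H_K$-invariants and then $\psi$-invariants. By Proposition \ref{berger}(1), we get an exact sequence
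\begin{equation}\label{iwex}
0\to H^1_{\Iw}(\Fil^1\LL)\to H^1_{\Iw}(\LL)\to H^1_{\Iw}(\MM).
\end{equation}
The weights of $V_n(\Fil^1\LL)$ are $\geq1$, so every class coming from $H^1(K_m,V_n(\Fil^1\LL))$ lies in $H^1_g$. This proves the ``if'' part of (1), and shows that $H^1_{\Iw}(\Fil^1\LL)\subset H^1_{\Iw}(\LL)_g$.

Let $y=(y_n)$ be a universal norm, with $y_n\in\bD(T_n(\LL))^{\psi=1}$. By Proposition \ref{berger}(2) and (3), the image of $y_n$ in $\bD(V_n(\LL)/\Fil^1V_n(\LL))$ is fixed by $\phi$. So the image of $(1-\phi)y_n$ in $\bA\otimes V_n(\LL)$ lies in $\bA\otimes\Fil^1V_n(\LL)$. Each coordinate of $(1-\phi)y$ therefore satisfies the condition of Theorem \ref{thB} with $j=1$, and lies in $\tH(\Fil^1\LL)$. Hence the image $\bar y$ of $y$ in $H^1_{\Iw}(\MM)$ is fixed by $\phi$, that is,
\[\bar y\in\varprojlim_nT_n(\MM)^{H_K}=\tH(\MM)^{H_K}.\]
Together with \eqref{iwex}, this proves (2).

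The image of $\bar y$ in $V_n(\MM)^{H_K}$ is a universal norm. By Lemma \ref{torsion} it maps to zero in each $H^1(K_m,V_n(\MM))$. As $V_n$ is exact, this completes the proof of (1).

Finally, suppose that the weights of $\LL$ are $\geq0$. Then so are those of $V_n(\MM)$, and Lemma \ref{torsion} shows that the image of $\bar y$ lies in $\Fil^1V_n(\MM)$ for all $n$. Theorem \ref{thB} gives $\bar y\in\tH(\Fil^1\MM)=0$, which is (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Take $\LL=\Zp(r-d)$, so that $\Fil^1\LL=0$. Given $m$, the scheme $X_n$ maps to $\operatorname{Spec}K_m$ for large $n$. Then $T_n(\LL)$ is induced from its $G_{K_m}$-stable summand $T_{m,n}$, the cohomology of the fibre over $K_m\subset\Kbar$. By Shapiro's lemma, $c_n$ is the corestriction of a unique class $c_{m,n}\in H^1(K_m,T_{m,n})$. This class is a component of the restriction of $c_n$, so it lies in $H^1_g$. By uniqueness, the $c_{m,n}$ are compatible in $m$ and $n$. The pairs $(m,n)$ in question are cofinal, so these classes define a universal norm with projections $c_n$. By Theorem \ref{thA}(1), $c_n$ vanishes in $H^1(K,V_n(\LL))$.
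\end{proof}

\begin{rema}
The same proof applies to every geometrically semisimple de Rham $\LL$ with $\Fil^1\LL=0$. This includes every de Rham $\LL$ which has a weight $\leq0$ and for which $\LL[1/p]$ is irreducible.

If the tower is \'etale and Galois with $p$-adic Lie group $\mathcal G$, then $\tH(\LL/\Fil^1\LL)$ is finitely generated over $\Zp[[\mathcal G]]$. The quotient $H^1_{\Iw}(\LL)_g/H^1_{\Iw}(\Fil^1\LL)$ is then a torsion module over $\Zp[[\mathcal G\times\Gamma_K]]$, as it is in dimension zero.
\end{rema}

\appendix
\section{List of notations}

The main symbols are listed by the place where they are introduced.

Introduction: $K$, $C$, $K_m$, $H_K$, $\Gamma_K$, $\chi$, $\Fil^j$, $X_n$, $X_\infty$, $d$, $\LL$, $T_n$, $V_n$, $\tH$, $H^1_{\Iw}(\LL)_g$.

\ref{I1}: $\Ainf$, $\AAinf$, $\theta$, $\varpi$, $\mathfrak m$, $\cH$, $\EE$, $\cE$, $\omega_y$, $\tilde\omega_y$.

\ref{I2}: $U$, $\Sigma$, $\Sigma_\infty$, $\partial_\Sigma$, $Q(\omega)$.

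\ref{I3}: $\vartheta$, $\cS$, $E$.

\ref{I4}: $M$, $E_\eta$, $Z$, $X^\circ$.

\ref{II2}: $\bA$, $\bD$, $\psi$.

\end{document}
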